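\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,centering,vscale=0.75,hscale=0.72]{geometry}
\usepackage{mathtools,amsthm,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\eps}{\varepsilon}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiterX\ip[2]{\langle}{\rangle}{#1,#2}
\numberwithin{equation}{section}

\begin{document}

\title[SPDEs in divergence form with critical noise]{Renormalization of SPDEs
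  with monotone drift\\ in divergence form and critical noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 60H15, 60H17; Secondary: 35B27, 35K55, 47H05}

\begin{abstract}
  We determine the behavior of stochastic PDEs with drift
  $\div\partial k(\nabla u)$ when the noise just fails to be of Hilbert-Schmidt
  class. The noise is white in time, has covariance $(-\Delta)^{-n/2}$ on the
  $n$-torus, and is cut off at frequency $N$. If its trace is normalized, the
  solutions converge as $N\to\infty$ to the solution of a deterministic equation
  of the same type, with a new potential obtained from $k$ by solving an explicit
  fully nonlinear parabolic equation. This holds for every coercive convex $k$,
  without growth, smoothness or ellipticity assumptions. For instance, the
  one-dimensional total variation flow becomes the curve shortening flow. For
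  uniformly elliptic $C^2$ potentials the fluctuations are Gaussian. If, in
  addition, the Hessian has a limit at infinity in each direction, no
  normalization is needed: the solutions converge to those of a linear stochastic
  heat equation whose coefficients are given by the same parabolic equation.
\end{abstract}

\maketitle

\section{Introduction}
We study, on the torus $\T^n=\R^n/\mathbb{Z}^n$, the equation
\begin{equation}\label{eq:0}
  du-\div\gamma(\nabla u)\,dt=G\,dW,\qquad u(0)=u_0,
\end{equation}
where $\gamma=\partial k$ for a convex function $k:\R^n\to\R$, and $W$ is a
cylindrical Wiener process on $L^2(\T^n)$. Equations of this type are well
understood when $G$ is a Hilbert-Schmidt operator. Potentials of polynomial
growth are covered by the variational theory \cite{KR,Pa}. Marinelli and Scarpa
\cite{MS1,MS2}, working on bounded domains and with multiplicative noise, showed
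that superlinear potentials can be allowed to grow at any rate.

These results stop at the Hilbert-Schmidt condition for a structural reason. By
It\^o's formula the dissipation $\gamma(\nabla u)\cdot\nabla u$ has to balance the
trace of the noise. When the trace is infinite, even the solution to the linear
equation has no square-integrable gradient, and $\gamma(\nabla u)$ has no evident
meaning. The borderline case is $G=(-\Delta)^{-n/4}$, where each octave of
frequencies carries the same energy and the equation is critical with respect to
scaling.

This paper treats the borderline case. We cut off the noise at frequency $N$ and
normalize its trace to be $\tau$, so that it tends to zero as a distribution. It
nonetheless changes the equation. Theorem~\ref{thm:main} shows that, for
\emph{every} coercive convex $k$, the solutions converge to the solution of
$\partial_t\bar u=\div\nabla K(\tau,\nabla\bar u)$, where
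\begin{equation}\label{eq:flow}
  \partial_sK(s,\xi)=\frac14\int_{S^{n-1}}\log\bigl(D^2K(s,\xi)\theta\cdot\theta\bigr)\,\mu(d\theta),
  \qquad K(0,\cdot)=k,
\end{equation}
and $\mu$ is the uniform probability measure on the sphere. For irregular $k$ the
flow \eqref{eq:flow} is extended by continuity, and the new flux is always locally
Lipschitz, even if $\gamma$ is multivalued. In the uniformly elliptic case we also
identify the fluctuations (Theorem~\ref{thm:clt}) and the limit of the solutions
driven by the critical noise at full strength (Theorem~\ref{thm:full}).

We are not aware of earlier results on \eqref{eq:0} at criticality. Otto and Weber
\cite{OW} proved H\"older continuity of $\nabla u$ for uniformly elliptic $\gamma$
and covariances decaying like $|m|^{-a}$, $a>n$; ours is the endpoint $a=n$. The
theory of quasilinear singular SPDEs (see, e.g., \cite{GH}) concerns subcritical
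equations. When the noise acts on a single small scale, as in the interface models
of \cite{FS} and their continuum versions \cite{CDS}, an effective flux appears as
well, but it is defined only implicitly, by a Gibbs measure or a cell problem.
Logarithmic normalizations of the noise have been studied for critical
\emph{semilinear} equations, e.g.\ in \cite{CSZ,CET}. Closest in spirit are the
works of Dunlap and Gu \cite{DGu} and Dunlap and Graham \cite{DGr} on the
two-dimensional nonlinear stochastic heat equation, where it is the noise
coefficient that is renormalized by a parabolic equation. From these papers, and
from the scale-by-scale homogenization of critical linear problems in
\cite{ABK,CMOW}, we take the idea of regarding the logarithm of the frequency as
the time of a martingale. Equation \eqref{eq:flow} resembles the local potential
approximation of the Wegner-Houghton equation \cite{WH}. Here it is exact.

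Our proof needs no invariant measure, no expansion in chaos, and no regularity
theory for \eqref{eq:0}. We construct an approximate solution by adding one octave
at a time. On small space-time boxes, each octave solves a linear equation whose
coefficients are the Hessian of $K$ at the gradient built so far. At every point,
gradient and flux are then martingales in the scale variable, and \eqref{eq:flow}
is the condition for them to end on the graph of $\gamma$. Since $k$ may grow
arbitrarily fast, both have to be kept bounded, which we achieve by switching off
the noise on a small random set. The true solution enters only at the end, through
monotonicity, as in the method of oscillating test functions. The fluctuations are
obtained from the linearized equation, following an idea that goes back to
\cite{NS}, and the argument that linearization commutes with the limit is adapted
from \cite{AFK}.

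\section{Main results}\label{sec:res}
Let $(e_m)_{m\in\mathbb{Z}^n\setminus\{0\}}$ be the real Fourier system, the
functions $e_m$ and $e_{-m}$ being $\sqrt2\cos(2\pi m\cdot x)$ and
$\sqrt2\sin(2\pi m\cdot x)$ in some order. Let $(\beta_m)$ be independent Brownian
motions, with natural filtration $(\cF_t)$. We set
\[
  W_N:=\sum_{0<|m|<N}|m|^{-n/2}e_m\beta_m,\qquad
  L_N:=\sum_{0<|m|<N}|m|^{-n}\sim|S^{n-1}|\log N,
\]
and we write $W_\infty$ for the series without cut-off. Throughout, $T\in\mathbb{N}$
and $\tau>0$ are fixed, and $k:\R^n\to\R$ is convex and \emph{coercive}, i.e.\
$k(\xi)\to\infty$ as $|\xi|\to\infty$.

Let $\cU(\lambda,\Lambda)$ be the set of $C^{1,1}$ functions with
$\lambda I\leq D^2k\leq\Lambda I$, and let $\cU$ be the union of these sets over
$0<\lambda\leq\Lambda$. We denote by $\cS$ the set of smooth elements of $\cU$
whose derivatives of order at least two are bounded. For potentials in $\cU$,
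solutions are meant in the usual variational sense. Any $k$ is a locally uniform
limit of elements of $\cS$: mollify its Moreau envelope and add a small multiple of
$|\xi|^2$.

\begin{defi}\label{def:sol}
  Let $u_0\in L^2$ and $w\in C([0,T];C^1(\T^n))$ with $w(0)=0$. The
  \emph{solution} to $du-\div\gamma(\nabla u)\,dt=dw$, $u(0)=u_0$, is the limit in
  $C([0,T];L^2)$ of the solutions corresponding to any sequence of potentials in
  $\cU$ that converges to $k$ locally uniformly.
\end{defi}

The limit exists and does not depend on the sequence (Lemma~\ref{lm:sol}). The
regularization used in \cite{MS1} to construct strong solutions is one such
sequence. For random $w$ the definition is applied path by path.

A \emph{classical solution} to the equation in \eqref{eq:flow} is a smooth solution
on $[0,\tau]\times\R^n$ with $D^2K>0$. The next statement defines the renormalized
potential. Additive constants play no role.

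\begin{prop}\label{prop:flow}
  \emph{(a)} If $k\in\cS\cap\cU(\lambda,\Lambda)$, then \eqref{eq:flow} has a
  classical solution $K$, called the \emph{flow} of $k$, such that
  $\lambda I\leq D^2K\leq\Lambda I$ and all derivatives of $D^2K$ are bounded.

  \emph{(b)} For every $k$ there is a coercive convex function $k_\tau$ with the
  following property: if $k^i\in\cS$ converge to $k$ locally uniformly, their flows
  satisfy $K^i(\tau,\cdot)-K^i(\tau,0)\to k_\tau$ locally uniformly. The map
  $\gamma_\tau:=\nabla k_\tau$ is locally Lipschitz.

  \emph{(c)} If $k\in\cU(\lambda,\Lambda)$, then
  $k_\tau\in\cS\cap\cU(\lambda,\Lambda)$.
\end{prop}

Given $u_0\in L^2$, let $u_N$ and $\bar u$ be the solutions to
\begin{align}
  du_N-\div\gamma(\nabla u_N)\,dt&=\sqrt{\tau/L_N}\,dW_N, & u_N(0)&=u_0,\label{eq:uN}\\
  \partial_t\bar u-\div\gamma_\tau(\nabla\bar u)&=0, & \bar u(0)&=u_0.\label{eq:ubar}
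\end{align}

\begin{thm}\label{thm:main}
  For every coercive convex $k$ and every $u_0\in L^2$,
  \[
    \lim_{N\to\infty}\,\sup_{t\leq T}\E\norm{u_N(t)-\bar u(t)}^2=0.
  \]
  The same holds if, in \eqref{eq:uN}, $k$ is replaced by potentials $k^N\in\cU$
  that converge to $k$ locally uniformly.
\end{thm}

The limit does not depend on the shape of the cut-off. Indeed, replacing $W_N$ by
the convolution of $W_\infty$ with a smooth mollifier at scale $1/N$ changes the
noise coefficient in \eqref{eq:uN} by an operator whose Hilbert-Schmidt norm tends
to zero.

\begin{coroll}\label{cor}
  \emph{(a)} If $n=1$ and $k(\xi)=|\xi|$, then
  $\gamma_\tau(\xi)=\frac2\pi\arctan\frac{4\xi}{\pi\tau}$. Hence
  $v:=4\bar u/(\pi\tau)$ solves the curve shortening equation
  \[
    \partial_tv=\frac{8}{\pi^2\tau}\,\frac{v_{xx}}{1+v_x^2}.
  \]
  \emph{(b)} Let $k(\xi)=|\xi|^p/p$, $p\geq1$, and let $v_N$ solve the $p$-Laplace
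  equation driven by $W_N$, with $v_N(0)=L_N^{1/p}u_0$. Then
  $L_N^{-1/p}v_N\bigl(L_N^{(2-p)/p}t\bigr)$ converges, in the sense of
  Theorem~\ref{thm:main}, to the solution of \eqref{eq:ubar} with $\tau=1$.
\end{coroll}

\begin{thm}\label{thm:clt}
  Let $k\in\cU\cap C^2$, and let $U$ be the mild solution to
  \[
    dU-\div\bigl(D^2k_\tau(\nabla\bar u)\nabla U\bigr)\,dt=\sqrt\tau\,dW_\infty,\qquad U(0)=0.
  \]
  Then $\sqrt{L_N}\,\ip{u_N(t)-\E u_N(t)}{f}\to\ip{U(t)}{f}$ in $L^2(\Omega)$ for
  all $t\leq T$ and $f\in L^2$.
\end{thm}

In the last result the noise is not attenuated.

\begin{thm}\label{thm:full}
  Let $k\in\cU\cap C^2$, and assume that $D^2k(R\theta)$ converges as
  $R\to\infty$, uniformly over $\theta\in S^{n-1}$. Let
  $k^\infty(\xi):=\lim_{R\to\infty}R^{-2}k(R\xi)$ and $A_*:=D^2(k^\infty)_1(0)$. If
  \[
    dv_N-\div\gamma(\nabla v_N)\,dt=dW_N,\qquad dv-\div(A_*\nabla v)\,dt=dW_\infty,
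  \]
  with $v_N(0)=v(0)=v_0\in L^2$, then $\ip{v_N(t)}{f}\to\ip{v(t)}{f}$ in
  $L^2(\Omega)$ for all $t\leq T$ and $f\in L^2$.
\end{thm}

We have not been able to extend the last two theorems to degenerate potentials,
such as the one of the $p$-Laplacian.

\medskip

The norm and the scalar product of $L^2=L^2(\T^n)$ are denoted by $\norm{\cdot}$
and $\ip{\cdot}{\cdot}$. We write $z=(x,t)$, we let $\Q$ be the product of $\P$ and
the normalized Lebesgue measure on $\T^n\times[0,T)$, and we let $\bE$ be the
expectation under $\Q$. For a positive definite symmetric matrix $A$ we set
\[
  \Sigma(A):=\int\frac{\theta\otimes\theta}{2A\theta\cdot\theta}\,\mu(d\theta),
  \qquad\text{so that}\quad\Sigma(A):A=\frac12.
\]
The following consequence of convexity will be used often: there are
$c_0,C_0,M_0>0$ such that every convex $k'$ with $|k'-k|\leq1$ on
$\{|\xi|\leq M_0\}$ satisfies
\begin{equation}\label{eq:coer}
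  k'(\xi)\geq c_0|\xi|-C_0\qquad\forall\xi\in\R^n.
\end{equation}

\section{The renormalization flow}\label{sec:flow}
This section proves Proposition~\ref{prop:flow}. Differentiating \eqref{eq:flow},
we see that a classical solution satisfies
\begin{equation}\label{eq:grad}
  \partial_s\nabla K=\tfrac12\Sigma(D^2K):D^2\nabla K.
\end{equation}
Let $\mathsf B$ be a cylindrical Wiener process on $L^2(\mu)$. Given $K$ and $\xi$,
define, up to explosion,
\[
  X_t=\xi+\int_0^t\!\!\int\frac{\theta}{\sqrt{2a_r(\theta)}}\,\mathsf B(dr,d\theta),
  \qquad Y_t:=\nabla K(\tau-t,X_t),
\]
where $A_t:=D^2K(\tau-t,X_t)$ and $a_t(\theta):=A_t\theta\cdot\theta$. The
coefficients of this SDE are locally Lipschitz. Let $(X',Y')$ be defined in the
same way, with the same $\mathsf B$, from a classical solution $K'$ and a point
$\xi'$.

\begin{lemma}\label{lm:mart}
  The processes $X$, $Y$ and $X_t\cdot Y_t-t/2$ are local martingales, and
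  $(X-X')\cdot(Y-Y')$ is a local supermartingale.
\end{lemma}
\begin{proof}
  The covariance of $dX$ is $\Sigma(A)\,dt$, so It\^o's formula and \eqref{eq:grad}
  give $dY=A\,dX$. The drift of $X\cdot Y$ is therefore $\Sigma(A):A=1/2$. The
  drift of $(X-X')\cdot(Y-Y')$ is
  \[
    \int\Bigl(\frac{\theta}{\sqrt{2a}}-\frac{\theta}{\sqrt{2a'}}\Bigr)\cdot
    \Bigl(\frac{A\theta}{\sqrt{2a}}-\frac{A'\theta}{\sqrt{2a'}}\Bigr)\,d\mu
    =-\int\frac{(\sqrt a-\sqrt{a'})^2}{2\sqrt{aa'}}\,d\mu\leq0.\qedhere
  \]
\end{proof}

\begin{lemma}\label{lm:smooth}
  Proposition~\ref{prop:flow}(a) holds. Moreover, the flow of $k\in\cS$ satisfies
  \begin{equation}\label{eq:sub}
    k(b)\geq k(\xi)+\nabla K(s,\xi)\cdot(b-\xi)-\frac s2
    \qquad\forall\, s\in[0,\tau],\ \xi,b\in\R^n.
  \end{equation}
\end{lemma}
\begin{proof}
  Let $l:\R\to\R$ be smooth and concave, equal to $\log$ on $[\lambda/2,2\Lambda]$,
  and increasing and affine near $\pm\infty$. Then
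  $F(A):=\frac14\int l(A\theta\cdot\theta)\,d\mu$ is smooth, concave and uniformly
  elliptic. By the Evans-Krylov theory \cite[\S6.4]{Kr}, the Cauchy problem
  $\partial_sV=F(D^2k+D^2V)$, $V(0)=0$, has a solution in the parabolic H\"older
  space $C^{2+\alpha}_b$, and by Schauder estimates all its derivatives are bounded.
  Set $K:=k+V$.

  Suppose that $\frac\lambda2I\leq D^2K\leq2\Lambda I$ on $[0,s]$. Then $K$ solves
  \eqref{eq:flow} on this interval. We apply Lemma~\ref{lm:mart} with $s$ in place
  of $\tau$ and $K'=K$. The coefficients being bounded, no localization is needed.
  Since $Y_s=\nabla k(X_s)$ and $Y'_s=\nabla k(X'_s)$,
  \begin{align*}
    (\xi-\xi')\cdot(Y_0-Y_0')&\geq\E(X_s-X_s')\cdot(Y_s-Y_s')\\
    &\geq\max\bigl(\lambda\E|X_s-X_s'|^2,\ \Lambda^{-1}\E|Y_s-Y_s'|^2\bigr)\\
    &\geq\max\bigl(\lambda|\xi-\xi'|^2,\ \Lambda^{-1}|Y_0-Y_0'|^2\bigr),
  \end{align*}
  where the last step is Jensen's inequality. Thus
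  $\lambda I\leq D^2K(s,\cdot)\leq\Lambda I$. As $D^2K$ is uniformly continuous,
  these bounds extend to all of $[0,\tau]$. Finally,
  \[
    (\xi-b)\cdot\nabla K(s,\xi)+\frac s2=\E(X_s-b)\cdot\nabla k(X_s)
    \geq\E k(X_s)-k(b)\geq k(\xi)-k(b).\qedhere
  \]
\end{proof}

Let $M\geq1$. We call a classical solution $K$ an \emph{$M$-approximation} of $k$ if
\begin{equation}\label{eq:close}
  k(b)\geq k(\xi)+\nabla K(s,\xi)\cdot(b-\xi)-\frac s2-\frac2M
  \qquad\forall\, s\in[0,\tau],\ |\xi|,|b|\leq3M.
\end{equation}
By \eqref{eq:sub}, this is the case for the flow of any $\hat k\in\cS$ with
$|\hat k-k|\leq1/M$ on $\{|\xi|\leq3M\}$. Taking $b=0$, and then maximizing over
$|b-\xi|=1$, we get for $|\xi|\leq2M$
\begin{equation}\label{eq:two}
  \xi\cdot\nabla K(s,\xi)\geq c_0|\xi|-C,\qquad
  |\nabla K(s,\xi)|\leq C+\max_{|b|\leq|\xi|+1}k(b),
\end{equation}
with $C$ depending only on $k$ and $\tau$.

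\begin{lemma}\label{lm:stab}
  Let $K$ and $K'$ be $M$-approximations of $k$, and let $|\xi|,|\xi'|\leq L<M$.
  Then
  \[
    (\xi-\xi')\cdot\bigl(\nabla K(\tau,\xi)-\nabla K'(\tau,\xi')\bigr)\geq-C(k,\tau,L)/M.
  \]
\end{lemma}
\begin{proof}
  Let $\sigma$ be the minimum of $\tau$ and the first time at which $|X|$ or $|X'|$
  equals $M$. By \eqref{eq:two} and Lemma~\ref{lm:mart},
  \[
    c_0\E|X_\sigma|-C\leq\E X_\sigma\cdot Y_\sigma\leq\xi\cdot\nabla K(\tau,\xi)+\tau/2\leq C(k,\tau,L),
  \]
  and likewise for $X'$. Hence $\P(\sigma<\tau)\leq C(k,\tau,L)/M$. Adding the
  inequalities \eqref{eq:close} for $K$ and $K'$ gives
  $(X_\sigma-X_\sigma')\cdot(Y_\sigma-Y_\sigma')\geq-(\tau-\sigma)-4/M$. The claim
  follows from the supermartingale property.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flow}(b) and (c)]
  Let $K^i$ be $M_i$-approximations of $k$, with $M_i\to\infty$. By \eqref{eq:two},
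  the convex functions $K^i(\tau,\cdot)-K^i(\tau,0)$ are locally equi-Lipschitz. Let
  $f$ and $f'$ be two limit points, possibly of different sequences.
  Lemma~\ref{lm:stab} gives $(\xi-\xi')\cdot(\nabla f(\xi)-\nabla f'(\xi'))\geq0$ at
  all points of differentiability. Letting $\xi'\to\xi$ from every direction, we
  obtain $\nabla f=\nabla f'$ almost everywhere. Thus all such sequences have the
  same limit $k_\tau$, which is coercive by \eqref{eq:two}.

  We now bound the Hessian by an argument of Aronson-B\'enilan type \cite{AB}. Let
  $K$ be the flow of an element of $\cS$. Set $P:=\partial_sK$, $P_1:=\partial_sP$
  and $a:=D^2K\theta\cdot\theta$. Then
  $P_1=\frac14\int a^{-1}D^2P\theta\cdot\theta\,d\mu$, and, by Jensen's inequality,
  \[
    \partial_sP_1-\tfrac12\Sigma(D^2K):D^2P_1
    =-\frac14\int\Bigl(\frac{D^2P\theta\cdot\theta}{a}\Bigr)^2d\mu\leq-4P_1^2.
  \]
  As $P_1$ is bounded, the maximum principle gives $P_1\leq1/(4s)$. Consequently
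  \[
    P(\tau,\cdot)\leq\bar P+\tfrac14\log2,\qquad
    \bar P:=\frac2\tau\int_{\tau/2}^\tau P(s,\cdot)\,ds
    =\frac2\tau\bigl(K(\tau,\cdot)-K(\tau/2,\cdot)\bigr).
  \]
  Suppose that $K$ is an $M$-approximation of $k$, and fix a ball centered at the
  origin, of radius $L<M$. By \eqref{eq:two}, $|\nabla\bar P|\leq C$ on this ball,
  with $C=C(k,\tau,L)$. Since $4P\leq\log(\Delta K/n)$, Jensen's inequality, the
  divergence theorem and \eqref{eq:two} also bound the mean of $\bar P$ over the
  ball from above. Hence $P(\tau,\cdot)\leq C$ on the ball. On the other hand, if
  $\Lambda_K$ is the largest eigenvalue of $D^2K$, then
  $4P\geq\log\Lambda_K+\int\log\theta_1^2\,d\mu$, and the last integral is finite.
  So $D^2K(\tau,\cdot)$ is locally bounded, uniformly in $M$. This proves (b).

  For (c), approximate $k$ by its mollifications, which belong to
  $\cS\cap\cU(\lambda,\Lambda)$. Their flows have Hessians between $\lambda I$ and
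  $\Lambda I$, and they solve the same equation $\partial_sK=F(D^2K)$. The interior
  Evans-Krylov and Schauder estimates, applied to $K$ minus an affine function,
  bound all derivatives of $D^2K(\tau,\cdot)$ uniformly.
\end{proof}

\section{Comparison with an auxiliary process}\label{sec:aux}
In this section $u_0$ is smooth. Let $M$ be large, depending on $k$ and $u_0$, and
let $\cU_M$ be the set of $k'\in\cU$ with $|k'-k|\leq1/M$ on $\{|\xi|\leq3M\}$. Fix
$\hat k\in\cS\cap\cU_M$, with flow $K$, and let $y$ solve
\[
  \partial_ty=\div\nabla K(\tau,\nabla y),\qquad y(0)=u_0.
\]
Comparison with translates gives $|\nabla y|\leq\norm{\nabla u_0}_{L^\infty}$, and
$y$ is smooth on $\T^n\times[0,T]$ by classical parabolic theory \cite{LSU}. We
denote by $u_N^{k'}$ the solution to \eqref{eq:uN} with potential $k'$.

\begin{prop}\label{prop:key}
  There is a constant $C$, depending only on $k$, $\tau$, $T$ and $u_0$, such that
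  \begin{equation}\label{eq:key}
    \limsup_{N\to\infty}\,\sup_{k'\in\cU_M}\,\sup_{t\leq T}\E\norm{u_N^{k'}(t)-y(t)}^2\leq C/M.
  \end{equation}
  If $\hat k\in\cU(\lambda,\Lambda)$, then, for $0<r\leq1$ and with $C$ depending
  also on $\lambda$,
  \begin{equation}\label{eq:anti}
    \limsup_{N\to\infty}\,\sup_{k'\in\cU_M\cap\,\cU(\lambda,\Lambda)}
    \Q\bigl(|\nabla u_N^{k'}|\leq r\bigr)
    \leq e^{4\lambda}\Bigl(\frac{r^2}{\tau}\Bigr)^{\lambda/(2\Lambda)}+\frac{C}{Mr^2}.
  \end{equation}
\end{prop}

We set
\begin{gather*}
  q_m:=\tau L_N^{-1}|m|^{-n},\qquad I_j:=\{m:2^{j-1}\leq|m|<2^j\},\\
  J:=\lfloor\log_2N\rfloor,\qquad j_0:=\lceil\sqrt J\,\rceil,\qquad h:=\tau/(J-j_0).
\end{gather*}
Let $\mathcal A$ be the compact set of symmetric matrices that satisfy the
ellipticity bounds of $\hat k$. By convergence of Riemann sums, as $N\to\infty$,
\begin{equation}\label{eq:riem}
  \frac1h\sum_{m\in I_j}q_m\to1,\qquad
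  \frac1h\sum_{m\in I_j}q_m\frac{m\otimes m}{2Am\cdot m}\to\Sigma(A),
\end{equation}
uniformly over $j_0<j\leq J$ and $A\in\mathcal A$. The sum of $q_m$ over the modes
$|m|<N$ that belong to none of these octaves tends to zero.

\subsection{A single octave}
Given a power of two $R$, set $\ell_j:=R2^{-j}$. For $N$ large and $j>j_0$, the
dyadic boxes
\[
  B=\bigl(x_B+[0,\ell_j)^n\bigr)\times[t_B,t_B+\ell_j^2)
\]
tile $\T^n\times[0,T)$. We call them boxes of \emph{level} $j$, and we write
$z_B=(x_B,t_B)$. Boxes of successive levels are nested. Let
$d(z,z'):=|x-x'|+|t-t'|^{1/2}$.

\begin{lemma}\label{lm:block}
  For every $\eps\in(0,1)$ there are $R$ and $H$ such that the following holds for
  $N$ large. For each box $B$ of level $j\in(j_0,J]$ and each $A\in\mathcal A$ there
  are adapted random fields $\phi$, $\rho$, $(g_m)_{m\in I_j}$, compactly supported
  in the interior of $B$, with these properties:
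  \begin{itemize}
  \item[(i)] they are measurable functions of $A$ and of the increments of
    $(\beta_m)_{m\in I_j}$ after $t_B$, the fields $\phi$ and $\rho$ are odd
    functions of these increments, and
    \[
      d\phi=\div(A\nabla\phi+\rho)\,dt+\sum_{m\in I_j}g_m\,d\beta_m;
    \]
  \item[(ii)] $|\phi|\leq H\ell_j$, and the pair $\Psi:=(\nabla\phi,\rho)$ satisfies
    \[
      |\Psi|\leq H\sqrt h,\qquad
      |\Psi(z)-\Psi(z')|\leq H\sqrt h\,\bigl(d(z,z')/\ell_j\bigr)^{1/2};
    \]
  \item[(iii)] the mean over $B$ of
    \[
      \E|\rho|^2+\bigl|\E\nabla\phi\otimes\nabla\phi-h\Sigma(A)\bigr|
      +\E\sum_{m\in I_j}|g_m-\sqrt{q_m}\,e_m|^2
    \]
    is at most $\eps h$.
  \end{itemize}
\end{lemma}
\begin{proof}
  We pass to the variables $2^j(x-x_B)$ and $4^j(t-t_B)$, and we multiply $\phi$ by
  $2^jh^{-1/2}$, and $\rho$ and $g_m$ by $h^{-1/2}$. The equation in (i) keeps its
  form, with rescaled Brownian motions $\tilde\beta_m$. The box becomes
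  $[0,R)^n\times[0,R^2)$, and the noise of the octave becomes
  $Z=\sum_{m\in I_j}f_m\tilde\beta_m$, where $f_m$ is the rescaled function
  $(q_m/h)^{1/2}e_m$. Its wave numbers lie between $\pi$ and $2\pi$, and
  $\sum f_m^2\leq2$ by \eqref{eq:riem}.

  Let $\psi$ solve $d\psi=A:D^2\psi\,dt+dZ$, $\psi(0)=0$, and let
  $\Theta:=\Delta^{-1}\psi$. The Fourier coefficients of $\psi$ are independent
  Ornstein-Uhlenbeck processes whose rates are bounded above and below. Hence each
  spatial derivative $\partial^\alpha\Theta$ has bounded variance and satisfies
  $\E|\partial^\alpha\Theta(z)-\partial^\alpha\Theta(z')|^2\leq Cd(z,z')^2$.
  Moreover,
  \begin{equation}\label{eq:cov}
    \Bigl|\E\nabla\psi\otimes\nabla\psi
    -\frac1h\sum_{m\in I_j}q_m\frac{m\otimes m}{2Am\cdot m}\Bigr|\leq Ce^{-ct}.
  \end{equation}
  All these bounds are uniform in $N$, $j$ and $A$.

  Choose $\chi_1\in C_c^\infty((0,1)^{n+1};[0,1])$, and set
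  $\chi(x,t):=\chi_1(x/R,t/R^2)$. Define
  \begin{gather*}
    \phi^0:=\Delta(\chi\Theta),\qquad g_m^0:=\Delta(\chi\Delta^{-1}f_m),\\
    \rho^0:=\nabla\bigl(\Theta\,\partial_t\chi-2A\nabla\chi\cdot\nabla\Theta-\Theta\,A:D^2\chi\bigr).
  \end{gather*}
  Applying $\Delta$ to the equation for $\chi\Theta$ shows that these fields satisfy
  (i). Every derivative of $\chi$ is bounded by $C(\chi_1)/R$. Therefore
  \[
    \E|\rho^0|^2+\E|\nabla\phi^0-\chi\nabla\psi|^2+\sum_m|g_m^0-\chi f_m|^2\leq C(\chi_1)/R^2.
  \]
  We first choose $\chi_1$ equal to one outside a set of small measure, then $R$
  large, then $N$ large. By \eqref{eq:riem} and \eqref{eq:cov}, the rescaled form of
  (iii) then holds with $\eps/2$.

  It remains to truncate. Let $\Phi:=(\phi^0,\nabla\phi^0,\rho^0)$, and let
  $|\Phi|_*$ be its $C^{1/2}$ norm on the box with respect to $d$. Since $\Phi$ is
  Gaussian, Kolmogorov's criterion gives $\E|\Phi|_*^4\leq C$, where $C$ now depends
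  on $\chi_1$ and $R$. Let $\Phi^s$ be the field obtained by replacing $Z$ with
  $Z(\cdot\wedge s)$. It is the conditional expectation of $\Phi$ given the noise up
  to time $s$, so $|\Phi^s|_*$ is a submartingale starting at zero. This
  submartingale is continuous: $\Phi$ is a bounded linear function of the
  finite-dimensional path $Z\in C^{1/4}$, and $s\mapsto Z(\cdot\wedge s)$ is
  continuous in $C^{1/4}$ because $Z\in C^{1/3}$. Set
  \[
    \sigma:=\inf\{s:|\Phi^s|_*\geq H'\}\wedge R^2,\qquad
    (\phi,\nabla\phi,\rho):=\Phi^\sigma,\qquad g_m:=g_m^01_{\{t\leq\sigma\}}.
  \]
  The stopping time $\sigma$ is even in $Z$, so (i) still holds. Since
  $|\Phi^\sigma|_*\leq H'$, so does (ii), for a suitable $H$. Doob's inequality
  gives $\P(\sigma<R^2)\leq C/H'^4$, and at every point
  \[
    \E|\Phi-\Phi^\sigma|^2\leq\E\bigl[|\Phi|^21_{\{\sigma<R^2\}}\bigr]\leq C/H'^2.
  \]
  Hence (iii) holds if $H'$ is large enough.
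\end{proof}

\subsection{Construction and a priori estimates}
Fix $\eps\in(0,1)$ and the corresponding $R$ and $H$. In the rest of this section:
\begin{itemize}
\item $C$ depends only on $k$, $\tau$, $T$ and $u_0$;
\item $O(\cdot)$ denotes a deterministic bound, uniform in $N$, $j$ and $z$, which
  may depend on $M$, $\hat k$, $\eps$ and $r$;
\item $o(1)$ denotes a quantity whose upper limit as $N\to\infty$ tends to zero as
  $\eps\to0$, for fixed $M$, $\hat k$ and $r$.
\end{itemize}

Let $s_j:=(J-j)h$, so that $s_{j_0}=\tau$ and $s_J=0$. Starting from
$\xi_{j_0}:=\nabla y$ and $\eta_{j_0}:=\nabla K(\tau,\nabla y)$, we define fields
$\xi_j$ and $\eta_j$ recursively, and we write
\[
  \zeta_j:=\eta_j-\nabla K(s_j,\xi_j).
\]
A box $B$ of level $j$ is called \emph{active} if
\[
  |\xi_{j-1}(z_B)|\leq M,\qquad|\zeta_{j-1}(z_B)|\leq1/M,
\]
and, in case $j>j_0+1$, the box of level $j-1$ containing it is active. On an
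active box we set $A_j:=D^2K(s_{j-1},\xi_{j-1}(z_B))$, and we let $\phi_j$,
$\rho_j$, $(g_m)_{m\in I_j}$ be given by Lemma~\ref{lm:block} with $A=A_j$. On the
other boxes all these fields are zero. Then
\[
  \xi_j:=\xi_{j-1}+\nabla\phi_j,\qquad\eta_j:=\eta_{j-1}+A_j\nabla\phi_j+\rho_j.
\]
We put $g_m:=0$ for the remaining modes. Both $A_j$ and the event that $B$ is
active are $\cF_{t_B}$-measurable, so all fields are adapted. With $\xi:=\xi_J$ and
$\eta:=\eta_J$, the process $\tilde u:=y+\sum_j\phi_j$ satisfies
\begin{equation}\label{eq:tilde}
  d\tilde u=\div\eta\,dt+\sum_mg_m\,d\beta_m,\qquad\tilde u(0)=u_0,\qquad
  \nabla\tilde u=\xi,\qquad|\tilde u-y|\leq H\ell_{j_0}.
\end{equation}

Now fix $z$, and let $\cG_j$ be the $\sigma$-algebra generated by the whole paths
of $\beta_m$, $|m|<2^j$. The matrix $A_j$, and the event that the box of level $j$
containing $z$ is active, are $\cG_{j-1}$-measurable. By the oddness in
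Lemma~\ref{lm:block}(i), $\nabla\phi_j(z)$ and $\rho_j(z)$ are martingale
differences with respect to $(\cG_j)$. Let $\kappa=\kappa(z)$ be the last level at
which the box containing $z$ is active. It is a $(\cG_j)$-stopping time, and
$\xi=\xi_\kappa$, $\eta=\eta_\kappa$. Set
\[
  \Gamma_j:=\bigl(\E[\nabla\phi_j\otimes\nabla\phi_j\,|\,\cG_{j-1}]-h\Sigma(A_j)\bigr)1_{\{j\leq\kappa\}}.
\]
Applying Lemma~\ref{lm:block}(iii) conditionally on $\cG_{j-1}$, box by box, gives
\begin{equation}\label{eq:small}
  \sum_j\bE\bigl(|\rho_j|^2+|\Gamma_j|\bigr)\leq\eps\tau.
\end{equation}

\begin{lemma}\label{lm:apriori}
  For $N$ large one has $|\xi|\leq M+1$ and $|\zeta_\kappa|\leq2/M$ everywhere.
  Moreover,
  \[
    \bE|\xi|\leq C+o(1),\qquad\Q(\kappa<J)\leq C/M+o(1).
  \]
\end{lemma}
\begin{proof}
  By Lemma~\ref{lm:block}(ii) and the smoothness of $y$, the oscillation of
  $\xi_{j-1}$, $\eta_{j-1}$ and $\zeta_{j-1}$ on a box of level $j$ is
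  \begin{equation}\label{eq:osc}
    O(\ell_{j_0})+O\Bigl(\sqrt h\sum_{i<j}(\ell_j/\ell_i)^{1/2}\Bigr)=O(\sqrt h).
  \end{equation}
  The increments from level $j-1$ to level $j$ are $O(\sqrt h)$ as well. Since the
  box of level $\kappa$ is active, the two pointwise bounds follow. If $\kappa<J$,
  the next box is not active, and \eqref{eq:osc} shows that, for $N$ large,
  \begin{equation}\label{eq:exit}
    |\xi|>M-1\qquad\text{or}\qquad|\zeta_\kappa|>1/(2M).
  \end{equation}

  Let $j\leq\kappa$, and evaluate the derivatives of $K$ at
  $(s_{j-1},\xi_{j-1}(z))$. By \eqref{eq:osc}, $D^2K=A_j+O(\sqrt h)$. Taylor's
  formula and \eqref{eq:grad} give
  \[
    \zeta_j-\zeta_{j-1}=\rho_j+(A_j-D^2K)\nabla\phi_j
    -\tfrac12D^2\nabla K:\bigl(\nabla\phi_j\otimes\nabla\phi_j-h\Sigma(A_j)\bigr)+O(h^{3/2}).
  \]
  The right-hand side is the sum of $\rho_j$, a martingale difference of size
  $O(h)$, the term $-\frac12D^2\nabla K:\Gamma_j$, and a remainder $O(h^{3/2})$.
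  There are at most $\tau/h$ levels, and $\zeta_{j_0}=0$. By orthogonality of
  martingale differences and \eqref{eq:small},
  \begin{equation}\label{eq:zeta}
    \bE|\zeta_\kappa|\leq\sqrt{\eps\tau}+\eps\tau\sup|D^3K|+O(\sqrt h)=o(1).
  \end{equation}
  Orthogonality, the identity $\Sigma(A):A=1/2$ and \eqref{eq:small} also yield
  \[
    \bE\,\xi\cdot\eta=\bE\,\xi_{j_0}\cdot\eta_{j_0}
    +\sum_j\bE\,\nabla\phi_j\cdot(A_j\nabla\phi_j+\rho_j)
    \leq\bE\,\xi_{j_0}\cdot\eta_{j_0}+\frac\tau2+o(1).
  \]
  The first term on the right is at most $C$, by \eqref{eq:two} and the Lipschitz
  bound on $y$. Again by \eqref{eq:two},
  \[
    \xi\cdot\eta=\xi\cdot\nabla K(s_\kappa,\xi)+\xi\cdot\zeta_\kappa\geq c_0|\xi|-C.
  \]
  Hence $\bE|\xi|\leq C+o(1)$. The last claim follows from \eqref{eq:exit},
  \eqref{eq:zeta} and Markov's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
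Let $k'\in\cU_M$ and $u:=u_N^{k'}$. It\^o's formula for $\norm{u}^2$ gives
$\bE\,\nabla k'(\nabla u)\cdot\nabla u\leq C$. By convexity and \eqref{eq:coer},
\begin{equation}\label{eq:L1}
  \bE|\nabla u|\leq C.
\end{equation}
By \eqref{eq:tilde} and It\^o's formula,
\begin{multline}\label{eq:ito}
  \frac12\E\norm{u(t)-\tilde u(t)}^2
  +\E\int_0^t\!\!\int_{\T^n}\bigl(\nabla k'(\nabla u)-\eta\bigr)\cdot(\nabla u-\xi)\\
  =\frac12\E\int_0^t\sum_{0<|m|<N}\norm{g_m-\sqrt{q_m}\,e_m}^2.
\end{multline}
The function $\sum_{m\in I_j}q_me_m^2$ is constant in space. We use
Lemma~\ref{lm:block}(iii) on the active boxes, and we recall that the unused modes
have vanishing total weight. This bounds the right-hand side of \eqref{eq:ito} by
\[
  T\bigl(\eps\tau+\tau\,\Q(\kappa<J)\bigr)+o(1)\leq C/M+o(1).
\]

To bound the integrand on the left from below, consider the convex function
\[
  b\longmapsto k'(b)-k'(\xi)-\nabla K(s_\kappa,\xi)\cdot(b-\xi).
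\]
It vanishes at $\xi$. By \eqref{eq:close} and $|\xi|\leq M+1$, it is at least
$-(s_\kappa/2+4/M)$ where $|b-\xi|\leq M$. By convexity, it is therefore at least
$-(s_\kappa/2+4/M)(1+|b-\xi|/M)$ everywhere. Since $|\zeta_\kappa|\leq2/M$ and
$s_J=0$,
\begin{equation}\label{eq:mono}
\begin{split}
  \bigl(\nabla k'(\nabla u)-\eta\bigr)\cdot(\nabla u-\xi)
  &\geq k'(\nabla u)-k'(\xi)-\eta\cdot(\nabla u-\xi)\\
  &\geq-\frac\tau2\,1_{\{\kappa<J\}}-\frac CM\bigl(1+|\nabla u|+|\xi|\bigr).
\end{split}
\end{equation}
Lemma~\ref{lm:apriori} and \eqref{eq:L1} now give
\[
  \sup_{t\leq T}\E\norm{u(t)-\tilde u(t)}^2\leq C/M+o(1),
\]
uniformly in $k'$. As $|\tilde u-y|\leq H\ell_{j_0}\to0$, letting $N\to\infty$ and
then $\eps\to0$ proves \eqref{eq:key}.

Assume next that $k',\hat k\in\cU(\lambda,\Lambda)$. Then
$\frac\lambda2|\nabla u-\xi|^2$ can be added to the lower bounds in
\eqref{eq:mono}, so that
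\begin{equation}\label{eq:gradclose}
  \lambda\,\bE|\nabla u-\xi|^2\leq C/M+o(1).
\end{equation}
Let
\[
  V(s,b):=(s+r^2)^{-\lambda/(2\Lambda)}\exp\Bigl(-\frac{\lambda|b|^2}{s+r^2}\Bigr).
\]
If $\lambda I\leq A\leq\Lambda I$, then $\Sigma(A)\leq I/(2\lambda)$ and
$\operatorname{tr}\Sigma(A)\geq1/(2\Lambda)$. A direct computation then gives
$\partial_sV\geq\frac12\Sigma(A):D^2V$. By Taylor's formula, on $\{j\leq\kappa\}$,
\[
  \E[V(s_j,\xi_j)\,|\,\cG_{j-1}]\leq V(s_{j-1},\xi_{j-1})+|\Gamma_j|\sup|D^2V|+O(h^{3/2}).
\]
Summing over $j$ and using \eqref{eq:small}, we obtain
$\bE\,V(s_\kappa,\xi)\leq\tau^{-\lambda/(2\Lambda)}+o(1)$. Hence
\[
  \Q(\kappa=J,\ |\xi|\leq2r)\leq e^{4\lambda}(r^2/\tau)^{\lambda/(2\Lambda)}+o(1).
\]
Together with \eqref{eq:gradclose} and Lemma~\ref{lm:apriori}, this proves
\eqref{eq:anti}.\qed

\section{Proof of the main result}\label{sec:pf}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
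  All the equations involved are contractive in $L^2$ with respect to the initial
  datum, so we may assume that $u_0$ is smooth. For each large $M$ choose
  $\hat k^M\in\cS\cap\cU_M$, and let $y^M$ be the corresponding function of
  Section~\ref{sec:aux}. By Proposition~\ref{prop:flow}(b) and Lemma~\ref{lm:sol},
  $y^M\to\bar u$ in $C([0,T];L^2)$.

  If $k^N\to k$ locally uniformly, then $k^N\in\cU_M$ for $N$ large, and the claim
  follows from \eqref{eq:key} by letting $M\to\infty$. For the potential $k$ itself,
  $u_N$ is the pathwise limit of solutions with potentials in $\cU_M$. By Fatou's
  lemma it also satisfies the bound \eqref{eq:key}, and we conclude in the same way.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
  (a) For $n=1$, equation \eqref{eq:grad} for $g=\partial_\xi K$ reads
  $4\partial_sg=g_{\xi\xi}/g_\xi$. It is satisfied by
  \[
    g(s,\xi):=\frac2\pi\arctan\frac{4\xi}{\pi s},\qquad s>0.
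  \]
  Moreover $|g|\leq1$ and
  \[
    |\xi|-g\xi=\frac2\pi|\xi|\arctan\frac{\pi s}{4|\xi|}\leq\frac s2.
  \]
  So a suitable primitive of $g(s+1/M,\xi)$ is a classical solution and an
  $M$-approximation of $|\xi|$. The proof of Proposition~\ref{prop:flow}(b) shows
  that any sequence of such approximations converges to $k_\tau$. Thus
  $\gamma_\tau=g(\tau,\cdot)$.

  (b) By the homogeneity of $k$ and Brownian scaling, the rescaled process has the
  law of the solution to \eqref{eq:uN} with $\tau=1$.
\end{proof}

\section{Linear response and Gaussian limits}\label{sec:clt}
Theorems~\ref{thm:clt} and~\ref{thm:full} follow from a single statement. Assume
that
\begin{equation}\label{eq:H}
  \begin{gathered}
    k^N\in\cU(\lambda,\Lambda)\cap C^2,\qquad k^N\to k\ \text{locally uniformly},\\
    (D^2k^N)\ \text{is equicontinuous on compact subsets of }\R^n\setminus\{0\}.
  \end{gathered}
\end{equation}
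Let $u_N$ solve \eqref{eq:uN} with potential $k^N$. Let $S_N(t,s)$ and $\bar S(t,s)$
be the evolution operators of $\partial_tw=\div(a\nabla w)$ with
$a=a_N:=D^2k^N(\nabla u_N)$ and with $a=D^2k_\tau(\nabla\bar u)$, respectively. They
are contractions on $L^2$. Given $s\leq t\leq T$, $e\in L^2$ and $\delta>0$, let
$u_N^\delta$ be the solution on $[s,T]$ with initial value $u_N(s)+\delta e$, and
set $w_N^\delta:=(u_N^\delta-u_N)/\delta$.

\begin{prop}\label{prop:lin}
  Assume \eqref{eq:H}, and let $\delta_N\downarrow0$. Then $S_N(t,s)e$ and
  $w_N^{\delta_N}(t)$ both converge to $\bar S(t,s)e$ in $L^2(\Omega;L^2)$.
  Moreover, for every $f\in L^2$,
  \begin{equation}\label{eq:gauss}
    \sqrt{L_N}\,\ip{u_N(t)-\E u_N(t)}{f}\longrightarrow
    \sqrt\tau\sum_m|m|^{-n/2}\int_0^t\ip{\bar S(t,s)e_m}{f}\,d\beta_m(s)
  \end{equation}
  in $L^2(\Omega)$.
\end{prop}
\begin{proof}
  We first show that
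  \begin{equation}\label{eq:tight}
    \lim_{r\to0}\,\limsup_{N\to\infty}\,\Q\bigl(|\nabla u_N|\notin[r,1/r]\bigr)=0.
  \end{equation}
  Large gradients are controlled by the energy estimate. For small gradients and
  smooth $u_0$, we use \eqref{eq:anti} with $\hat k$ a mollification of $k$, and let
  $M\to\infty$. The resulting bound does not depend on $u_0$. It extends to
  $u_0\in L^2$, with $r$ replaced by $2r$ on the right, because two solutions with
  the same noise satisfy
  $2\lambda\int_0^T\norm{\nabla u-\nabla u'}^2\leq\norm{u_0-u_0'}^2$.

  By contractivity we may assume that $e$ is smooth. The function $w_N^\delta$ solves
  the linear equation with initial value $e$ and coefficients
  \[
    a_N^\delta:=\int_0^1D^2k^N(\nabla u_N+\vartheta\delta\nabla w_N^\delta)\,d\vartheta.
  \]
  In particular $\int_s^T\norm{\nabla w_N^\delta}^2\leq C$. Let
  $w_N:=S_N(\cdot,s)e$. By the parabolic Meyers estimate (see, e.g.,
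  \cite[Ch.~2, \S2]{BLP}), there is $\varrho>2$, depending only on $n$, $\lambda$
  and $\Lambda$, such that the $L^\varrho$ norm of $\nabla w_N$ on $\T^n\times(s,T)$
  is bounded by a deterministic constant independent of $N$. The energy estimate and
  H\"older's inequality give
  \[
    \norm{w_N^\delta(t)-w_N(t)}^2\leq C\int_s^T\!\!\int|a_N^\delta-a_N|^2|\nabla w_N|^2
    \leq C\Bigl(\int_s^T\!\!\int|a_N^\delta-a_N|\Bigr)^{1-2/\varrho}.
  \]
  The set where $\delta|\nabla w_N^\delta|>\sqrt\delta$ has measure at most
  $C\delta$. On its complement, wherever $|\nabla u_N|\in[r,1/r]$, the difference
  $a_N^\delta-a_N$ is uniformly small for small $\delta$, by \eqref{eq:H}. With
  \eqref{eq:tight} we get
  \begin{equation}\label{eq:unif}
    \lim_{\delta_0\to0}\,\limsup_{N\to\infty}\,\sup_{\delta\leq\delta_0}
    \E\norm{w_N^\delta(t)-w_N(t)}^2=0.
  \end{equation}

  Let $\bar u^\delta$ be the solution to the limit equation with value
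  $\bar u(s)+\delta e$ at time $s$. For fixed $\delta$, Theorem~\ref{thm:main},
  applied on $[0,s]$ and on $[s,T]$, and contractivity show that
  $w_N^\delta(t)\to(\bar u^\delta(t)-\bar u(t))/\delta$ in $L^2(\Omega;L^2)$. Since
  $D^2k_\tau$ is Lipschitz by Proposition~\ref{prop:flow}(c), the estimate above also
  shows that this quotient tends to $\bar S(t,s)e$ as $\delta\to0$. In view of
  \eqref{eq:unif}, the first assertion follows.

  The random variable $\ip{u_N(t)}{f}$ is Lipschitz with respect to Cameron-Martin
  shifts of the Brownian motions, and its directional derivatives are given by the
  linearized equation. It is therefore Malliavin differentiable, and its derivative
  with respect to $\beta_m$ at time $s\leq t$ is
  $\sqrt{q_m}\,\ip{S_N(t,s)e_m}{f}$. By the Clark-Ocone formula \cite[\S1.3]{Nu},
  the left-hand side of \eqref{eq:gauss} equals
  \[
    \sqrt\tau\sum_{0<|m|<N}|m|^{-n/2}\int_0^t
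    \E\bigl[\ip{S_N(t,s)e_m}{f}\,\big|\,\cF_s\bigr]\,d\beta_m(s).
  \]
  Each term converges in $L^2(\Omega)$, by the first assertion and dominated
  convergence. By Bessel's inequality,
  $\sum_m\ip{e_m}{S_N(t,s)^*f}^2\leq\norm{f}^2$. So the terms with $|m|>m_0$
  contribute at most $\tau t\,m_0^{-n}\norm{f}^2$ to the second moment, uniformly in
  $N$. The same bound holds for the limit, and \eqref{eq:gauss} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
  Apply Proposition~\ref{prop:lin} with $k^N=k$. The right-hand side of
  \eqref{eq:gauss} is $\ip{U(t)}{f}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
  Set $\delta_N:=L_N^{-1/2}$ and $k^N(\xi):=\delta_N^2\,k(\xi/\delta_N)$. The
  Hessians $D^2k^N(\xi)=D^2k(\xi/\delta_N)$ converge locally uniformly on
  $\R^n\setminus\{0\}$, and $k^N\to k^\infty$ locally uniformly by Taylor's formula.
  So \eqref{eq:H} holds, with limit $k^\infty$.

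  The process $\delta_Nv_N$ solves \eqref{eq:uN} with potential $k^N$, $\tau=1$ and
  initial datum $\delta_Nv_0$. Let $u_N$ solve the same equation with initial datum
  zero. With $s=0$ and $e=v_0$ we then have
  \[
    v_N=w_N^{\delta_N}+\sqrt{L_N}\,u_N.
  \]
  The law of $u_N(t)$ is invariant under translations and its spatial mean is zero,
  so $\E u_N(t)=0$. Moreover $\bar u=0$, so $\bar S$ is the semigroup generated by
  $\div(A_*\nabla\,\cdot)$. By Proposition~\ref{prop:lin}, $\ip{v_N(t)}{f}$
  converges to
  \[
    \ip{\bar S(t,0)v_0}{f}+\sum_m|m|^{-n/2}\int_0^t\ip{\bar S(t,s)e_m}{f}\,d\beta_m(s)
    =\ip{v(t)}{f}.\qedhere
  \]
\end{proof}

\appendix
\section{A remark on the notion of solution}
The following lemma justifies Definition~\ref{def:sol}.

\begin{lemma}\label{lm:sol}
  Let $k^i\in\cU$ converge locally uniformly to a coercive convex function $k$. Let
  $u_0\in L^2$ and $w\in C([0,T];C^1(\T^n))$ with $w(0)=0$. Then the solutions to
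  $du^i-\div\nabla k^i(\nabla u^i)\,dt=dw$, $u^i(0)=u_0$, converge in
  $C([0,T];L^2)$, and the limit does not depend on the sequence.
\end{lemma}
\begin{proof}
  By contractivity we may assume that $u_0$ is smooth. Write
  $\eta^i:=\nabla k^i(\nabla u^i)$. Testing the equation with $u^i-w$ gives
  \[
    \int_0^T\!\!\int\eta^i\cdot(\nabla u^i-\nabla w)\leq\tfrac12\norm{u_0}^2.
  \]
  Convexity, applied at the point $\nabla w+\eta^i/|\eta^i|$ (or at $\nabla w$ if
  $\eta^i=0$), gives
  \[
    \eta^i\cdot(\nabla u^i-\nabla w)\geq|\eta^i|+k^i(\nabla u^i)
    -\max_{|b|\leq1+\norm{\nabla w}_{L^\infty}}k^i(b).
  \]
  By \eqref{eq:coer}, $\eta^i$ is thus bounded in $L^1(\T^n\times(0,T))$, uniformly
  for large $i$ and for $w$ in bounded sets. If $\check u^i$ corresponds to a second
  path $\check w$, monotonicity then yields
  \[
    \sup_{t\leq T}\norm{(u^i-w)-(\check u^i-\check w)}^2\leq C\norm{\nabla w-\nabla\check w}_{L^\infty}.
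  \]
  We may therefore assume that $w$ is smooth as well. Comparison with translates now
  gives $|\nabla u^i|\leq L$, with $L$ independent of $i$. By convexity,
  \[
    (\eta^i-\eta^j)\cdot(\nabla u^i-\nabla u^j)\geq-2\max_{|b|\leq L}|k^i(b)-k^j(b)|.
  \]
  Hence $(u^i)$ is a Cauchy sequence in $C([0,T];L^2)$. Interlacing two sequences
  shows that they have the same limit.
\end{proof}

\end{document}
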